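\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\adj}{\mathsf A}
\DeclareMathOperator{\per}{per}

\title{Average-Case Hardness of the Permanent\\ of a Random Sign Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The permanent is hard on average over large finite fields and for Gaussian matrices. Both proofs interpolate along a line of nearly random matrices, and no such line is available when the entries are independent signs. We give a worst-case to average-case reduction for this distribution. Under the randomized Exponential Time Hypothesis, no polynomial-time algorithm computes the permanent, or even its square, on a $1-o(1)$ fraction of the matrices in $\{\pm1\}^{n\times n}$. The reduction reads a constant number of binary digits of each answer. We show that these digits form a low-degree function along certain subgroups of the orthogonal group over $\F_2$, so they can be interpolated within an orbit of that group. Resampling a single row then moves a suitable worst-case instance into a typical orbit.
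\end{abstract}

\section{Introduction}

Computing the permanent is \#P-hard \cite{valiant}, and it is the standard example of a problem whose random instances are as hard as its worst ones. The usual argument joins a given matrix to a random matrix by a line. On that line the permanent is a polynomial of degree at most $n$, so $n+1$ evaluations recover the desired value. This requires entries that take many values. A line contains at most two sign matrices.

We consider a uniformly random $X\in\{\pm1\}^{n\times n}$. Its permanent has been studied closely in probability \cite{taovu}. It also arises in quantum computing, since a quantum computer can sample a sign matrix with probability proportional to $\per(X)^2$. The argument of Fefferman and Umans that this task is classically hard assumes that these numbers are hard to approximate on average \cite{fu}. To our knowledge, it was open whether even their \emph{exact} computation is hard on average under a standard worst-case assumption. We prove that it is.

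\paragraph{Related Work.}
Lipton \cite{lipton} gave the interpolation argument over finite fields whose size grows with $n$. Later work lowered the required success probability, eventually to an inverse polynomial \cite{gs,fl,cps}. Aaronson and Arkhipov \cite{aa} adapted the argument to Gaussian matrices, and Bouland, Datta, Fefferman and Hern\'andez \cite{bdfh} greatly improved its tolerance of additive error. These reductions prove \#P-hardness, but none applies to entries with two possible values.

For Boolean inputs, reductions are known for counting problems given by polynomials of small degree, such as counting cliques of fixed size \cite{bbb,goldreich}. Polynomials of degree $d$ over $\F_2$ can be corrected by summing over a random cube of dimension $d+1$ \cite{akklr}. We use this identity for functions with values in $\Z/2^j$, the nonclassical polynomials of \cite{tz}. Applied directly to the permanent, it would need exponentially many queries.

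A third line of work concerns residues in the worst case. Valiant \cite{valiant} computes the permanent modulo $2^j$ in time $n^{O(j)}$, and Curticapean and Xia \cite{cx} prove parameterized hardness in $j$. See \cite{cdh} for matchings of a given size. The last step of our reduction encodes cliques by matchings with one edge of each color, an idea of Curticapean and Marx \cite{cm}.

\paragraph{Contributions.}
Assume the randomized Exponential Time Hypothesis. We show that every algorithm for $\per(X)^2$ with running time $O(n^c)$ errs with probability at least $2^{-O(c^6)}$ for infinitely many $n$ (Corollary~\ref{cor:main}). The proof has three parts.
\begin{itemize}
\item After a fixed power of two is removed, the permanent modulo $2^j$ has degree $O(j)$ along large abelian subgroups of the binary orthogonal group. This degree does not depend on $n$.
\item The group preserves a characteristic polynomial, so it cannot randomize an instance by itself. For matrices that we call cyclic, resampling one row makes this polynomial exactly uniform.
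\item Clique detection reduces to computing the same residues for cyclic matrices with one row appended.
\end{itemize}

\section{Preliminaries}

\textbf{Assumption 1 (Randomized ETH \cite{ipz}):} For some $\delta_0>0$, no bounded-error randomized algorithm decides 3-SAT on $N$ variables in time $O(2^{\delta_0N})$.

\medskip
We use a standard consequence \cite{chkx}. There is $\delta>0$ such that, for every sufficiently large fixed $h$, no bounded-error algorithm detects an $h$-clique in a $\nu$-vertex graph in time $O(\nu^{\delta h})$.

We identify a 0/1 matrix $B$ with a bipartite graph on its rows and columns. Let $m_k(B)$ be the number of its matchings with $k$ edges, and let $M_B(z)=\sum_k m_k(B)z^k$. Every sign matrix is $J-2B$ for a unique $B$, where $J$ is the all-ones matrix. Expanding each product gives
\[
\per(J-2B)=\sum_{k=0}^n(-2)^k(n-k)!\,m_k(B).
\]
Call $n$ \emph{admissible} if it is odd and $2^a-1\le n<3\cdot2^{a-1}-1$ for an integer $a$. For such $n$, put $k_0=n-2^a+1$ and
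\[
\lambda_k=\frac{(-2)^k(n-k)!}{2^{n-a}},\qquad
F(B)=\frac{\per(J-2B)}{2^{n-a}}=\sum_k\lambda_km_k(B).
\]
By Legendre's formula, the $2$-adic valuation of $\lambda_k$ is $a$ minus the binary digit sum of $n-k$. Among $0,\dots,n$, this digit sum is at most $a$, with equality only at $2^a-1$. Hence
\begin{equation}\label{eq:spike}
\lambda_k\in\Z\text{ for all }k,\qquad \lambda_k\text{ is odd}\iff k=k_0 .
\end{equation}
We write $\Lambda$ for the linear functional $z^k\mapsto\lambda_k$ on polynomials of degree at most $n$, so that $F(B)=\Lambda(M_B)$.

Let $n=2q+1$ and $O_n=\{g\in\F_2^{n\times n}:g^\top g=I\}$. Since $x\cdot x=x\cdot\one$ over $\F_2$, this group fixes $\one$. The dot product is alternating and nondegenerate on the complementary subspace $E=\one^\perp$. Thus $O_n\cong \mathrm{Sp}_{2q}(\F_2)$. In particular, $O_n$ is generated by the transvections $I+ww^\top$ with $w\in E$, it is simple for $q\ge3$, and
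\begin{equation}\label{eq:order}
0.68\cdot2^{n(n-1)/2}\le|O_n|\le2^{n(n-1)/2}.
\end{equation}
One samples from $O_n$ in polynomial time by choosing a random symplectic basis of $E$. Products $gB$ and $Bg$ with $g\in O_n$ are computed modulo $2$ and then read as 0/1 matrices.

\section{Two-Stage Self-Correction}

The Cauchy--Binet formula gives
\begin{equation}\label{eq:cb}
M_B(z)\equiv\det(I+zB^\top B)\pmod 2 .
\end{equation}
So $F$ modulo $2$ is unchanged when $B$ is multiplied on either side by an element of $O_n$. We will see that the next few digits of $F$ do change, but with low degree. However, \eqref{eq:cb} also exhibits $n$ bits that these multiplications cannot randomize. The following condition, a binary analogue of controllability in linear systems, lets one row supply them.

\begin{definition}[Cyclic Matrix]
Let $\adj$ be the adjacency matrix over $\F_2$ of the bipartite graph of a 0/1 matrix. Let $\one_{\rm row}$ and $\one_{\rm col}$ indicate its two sides. The matrix is \emph{cyclic} if no proper $\adj$-invariant subspace contains both $\one_{\rm row}$ and $\one_{\rm col}$.
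\end{definition}

\begin{example}\label{ex:cyclic}
A single isolated vertex is cyclic. So is a path with an even number of vertices, because $\adj\one_{\rm col}$ indicates one endpoint, and an endpoint generates the whole space. A direct sum of cyclic matrices is cyclic if the characteristic polynomials of their adjacency matrices are pairwise coprime, because the projections onto the summands are then polynomials in $\adj$.
\end{example}

For an $(n-1)\times n$ matrix $A$ and $\rho\in\F_2^n$, let $A_\rho$ be $A$ with the row $\rho$ appended. Let $W$ be the $n\times q$ integer matrix with columns $e_{2i-1}-e_{2i}$. For $\gamma\in O_n$ and symmetric $\sigma\in\F_2^{q\times q}$, define
\[
g_{\gamma,\sigma}=\gamma(I+W\sigma W^\top)\gamma^{-1}\bmod 2 .
\]
This matrix is symmetric and squares to $I$, so it lies in $O_n$. It is affine in $\sigma$ and equals $I$ at $\sigma=0$.

Fix a precision $j\ge1$, and let $f$ be an integer-valued function on a vector space over $\F_2$. A \emph{cube step} draws independent uniform vectors $\tau_1,\dots,\tau_{13j}$ and replaces $f(0)$ by
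\begin{equation}\label{eq:cube}
\sum_{\varnothing\ne T\subseteq[13j]}(-1)^{|T|+1}f\Big(\sum_{i\in T}\tau_i\Big).
\end{equation}
Each argument in this sum is uniformly distributed.

\begin{definition}[Two-Stage Corrector]\label{def:corrector}
Let $n$ be admissible, let $\mathcal A$ be an algorithm meant to compute $\per(X)^2$, and let $R$ be the absolute constant of Lemma~\ref{lem:mix}. Given $A$ and $\rho$, evaluate $F(A_\rho)^2$ modulo $2^j$ as follows, using fresh randomness in every step.

\textbf{Stage 1:} Apply a cube step to $\tau\mapsto F(A_{\rho+\tau})^2$.

\textbf{Stage 2:} In each of $R$ rounds, expand every pending value $F(B)^2$ by a cube step for $\sigma\mapsto F(g_{\gamma,\sigma}B)^2$, with $\gamma$ uniform in $O_n$. Then run $R$ more rounds with $\sigma\mapsto F(Bg_{\gamma,\sigma})^2$.

Finally, replace each pending value $F(B)^2$ by $\lfloor\mathcal A(J-2B)/4^{n-a}\rfloor$ and output the signed sum modulo $2^j$.
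\end{definition}

The corrector makes at most $Q=2^{13j(2R+1)}$ queries, a number independent of $n$.

\section{Theoretical Results}

Throughout, the \emph{error} of $\mathcal A$ at size $n$ is the probability that $\mathcal A(X)\ne\per(X)^2$, over a uniform sign matrix $X$ and the coins of $\mathcal A$. All theorems are proved in Appendix~\ref{app}. The first says that the corrector is right whenever its queries are answered correctly.

\begin{theorem}\label{thm:degree}
For each function $f$ in Definition~\ref{def:corrector} and all $\tau_1,\dots,\tau_{13j}$, the sum \eqref{eq:cube} is congruent to $f(0)$ modulo $2^j$.
\end{theorem}

The proof compares $m_k$ with the sum of all $k\times k$ minors. Modulo $2^j$, the former is obtained from the latter by a differential operator of order $O(j)$. The sum of minors is invariant under an integer lift of $O_n$, and the chain rule then bounds the degree.

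Next we show that the queries are close enough to uniform.

\begin{theorem}\label{thm:queries}
Let $A$ be cyclic, and let $\mathcal A$ have error at most $\varepsilon$ at size $n$. For every integer $s\ge1$, each query of the corrector is answered incorrectly with probability at most
\[
3\cdot4^{s^2}\varepsilon+10\cdot2^{-s/2}+o(1),
\]
where the last term depends only on $n$.
\end{theorem}

The first term accounts for large orbits of $O_n\times O_n$, on which the query distribution has bounded density. The second bounds the chance of landing elsewhere. The third is the mixing error of Stage~2.

Choose $s=O(j)$ with $10\cdot2^{-s/2}\le1/(12Q)$, and put $\varepsilon_j=1/(36Q\cdot4^{s^2})=2^{-O(j^2)}$. A union bound gives the following.

\begin{corollary}\label{cor:correct}
Fix $j$, and let $n$ be admissible and sufficiently large. If $\mathcal A$ has error at most $\varepsilon_j$ at size $n$, then for every cyclic $A$ and every $\rho$, the corrector outputs $F(A_\rho)^2\bmod2^j$ with probability at least $2/3$.
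\end{corollary}

This is a worst-case guarantee, so its error can be reduced by repetition. It yields only the square of one linear combination of matching numbers. We recover all of them by adjoining a long path.

\begin{theorem}\label{thm:extract}
Fix $j\ge2$, and suppose that $\mathcal A$ has error at most $\varepsilon_{j+1}$ at all large sizes. Let $B$ be a cyclic $b\times b$ matrix that is invertible modulo $2$, with $b$ odd. Then $M_B\bmod2^j$ can be computed with bounded error using $O_j(b^2\log b)$ calls to $\mathcal A$ on matrices of order $O(b^2)$, and $O_j(b^{O(1)})$ further time.
\end{theorem}

\subsection{Hardness on Average}

Every graph can be encoded in matrices of this kind, which gives the reduction.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Fix $h\ge2$ and $c\ge1$. If $\mathcal A$ runs in time $O(n^c)$ and has error at most $2^{-Ch^6}$ at all large sizes, then $h$-cliques in $\nu$-vertex graphs can be detected with bounded error in time $O_{h,c}(\nu^{2c+C})$.
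\end{theorem}

Under Assumption 1, this running time is impossible once $h$ is a large enough multiple of $c$.

\begin{corollary}\label{cor:main}
Under Assumption 1, there is a constant $C'$ such that every randomized algorithm for $\per(X)^2$ with running time $O(n^c)$, $c\ge1$, has error at least $2^{-C'c^6}$ for infinitely many $n$. In particular, no polynomial-time algorithm computes $\per(X)$ or $\per(X)^2$ on a $1-o(1)$ fraction of sign matrices.
\end{corollary}

\begin{remark}
The number of queries is exponential in $j$, so our method does not prove \#P-hardness. The tolerated error is a constant that depends on $c$. The result concerns exact computation, and it leaves open the approximation conjecture of \cite{fu}.
\end{remark}

\appendix
\section{PROOFS}\label{app}

\subsection*{Theorem~\ref{thm:degree}}

A \emph{bit} on a vector space over $\F_2$ is an affine function to $\F_2$ whose values are read as the integers $0$ and $1$. Write $\Delta_\tau f(x)=f(x+\tau)-f(x)$.

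\begin{lemma}\label{lem:bits}
Suppose that $f$ is congruent modulo $2^j$ to an integer polynomial of degree at most $D$ in bits. Then every $(D+j)$-fold difference of $f$ vanishes modulo $2^j$.
\end{lemma}

\begin{proof}
A bit has the form $(1-(-1)^{\alpha})/2$ with $\alpha$ affine. Each difference multiplies $(-1)^\alpha$ by $0$ or $-2$. So for $i\ge1$, an $i$-fold difference of a bit is divisible by $2^{i-1}$. By the product rule, a $(D+j)$-fold difference of a monomial is a sum of products in which $D+j$ differences are distributed among at most $D$ translated bits. Each such product is divisible by $2^j$.
\end{proof}

Let $d_k(C)$ be the sum of all $k\times k$ minors of an $n\times n$ matrix $C$. Let $U$ be the skew-symmetric matrix with all entries above the diagonal equal to $1$, and put
\[
\widetilde O_n=\{\Gamma\in \mathrm{GL}_n(\Z):\ \Gamma^\top U\Gamma=U,\ \one^\top\Gamma=\one^\top\}.
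\]

\begin{lemma}\label{lem:lift}
For $\Gamma\in\widetilde O_n$, we have $d_k(\Gamma C)=d_k(C)$ identically in $C$. For each fixed $\gamma\in O_n$, there are matrices $\Gamma_\sigma\in\widetilde O_n$ congruent to $g_{\gamma,\sigma}$ modulo $2$ such that the entries of $\Gamma_\sigma$ and $\Gamma_\sigma^{-1}$ are integer polynomials of degree at most one in bits of $\sigma$.
\end{lemma}

\begin{proof}
We use the minor summation formula \cite{okada,stembridge}. The sum of the maximal minors of an $n\times k$ matrix $V$ equals
\[
\mathrm{Pf}(V^\top UV)\quad(k\text{ even}),\qquad
\mathrm{Pf}\begin{pmatrix}V^\top UV&V^\top\one\\-\one^\top V&0\end{pmatrix}\quad(k\text{ odd}).
\]
Both expressions are unchanged by $V\mapsto\Gamma V$. Summing over all sets of $k$ columns of $C$ proves the first claim.

Now let $V$ be an integer matrix with $\one^\top V=0$ and $V^\top UV=0$, and let $S$ be a symmetric integer matrix. Direct multiplication shows that $I+VSV^\top U$ lies in $\widetilde O_n$ and has inverse $I-VSV^\top U$. Since $U\equiv I+J$, it reduces to $I+VSV^\top$ modulo $2$.

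Every $w\in E$ lifts to an integer vector with sum zero. Taking $V$ to be this vector lifts the transvection $I+ww^\top$. Hence $\gamma$ has a lift $\tilde\gamma\in\widetilde O_n$. We may also take $V=W$, because $U$ is constant on $\{2i-1,2i\}\times\{2i'-1,2i'\}$ for $i\ne i'$. Reading $\sigma$ as a 0/1 matrix, set $\Gamma_\sigma=\tilde\gamma(I+W\sigma W^\top U)\tilde\gamma^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
The claim is that the $13j$-fold difference of $f$ at $0$ vanishes modulo $2^j$. By Lemma~\ref{lem:bits}, it suffices to show that $F$, before squaring, is congruent to a polynomial of degree at most $6j$ in bits. In Stage 1 this is immediate, since $F$ is affine in each row. Right multiplication reduces to left multiplication by transposing. It remains to treat $m_k(C)$ for $C=g_{\gamma,\sigma}B$. Each entry of $C$ is a bit of $\sigma$.

Call a pair of cells $(r,c),(r',c')$ \emph{inverted} if $r<r'$ and $c>c'$. For a set $\mu$ of cells, let $C^\mu$ be the product of the corresponding entries. Then $d_k(C)=\sum_\mu(-1)^{\mathrm{inv}(\mu)}C^\mu$, summed over sets of $k$ cells in distinct rows and columns. The same sum without signs is $m_k(C)$. Write $1=(-1)^{\mathrm{inv}(\mu)}(1-2)^{\mathrm{inv}(\mu)}$ and expand the last factor. This gives
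\begin{equation}\label{eq:expand}
m_k(C)\equiv\sum_{|\mathcal P|<j}(-2)^{|\mathcal P|}\,C^{I}\,\partial_I d_k(C)\pmod{2^j}.
\end{equation}
Here $\mathcal P$ ranges over sets of inverted pairs, $I$ is the set of cells in these pairs, and $\partial_I$ differentiates once in each cell of $I$. Note that $|I|<2j$.

Put $Z=C-\Gamma_\sigma B$, with the product taken over $\Z$. The entries of $Z$ have degree at most one in bits, and their values are even. For a matrix $Y$ of indeterminates, Lemma~\ref{lem:lift} gives
\[
d_k(C+Y)=d_k\big(B+\Gamma_\sigma^{-1}(Z+Y)\big)=\sum_r P_r\big(\Gamma_\sigma^{-1}(Z+Y)\big),
\]
where $P_r$ is the homogeneous part of degree $r$ of $T\mapsto d_k(B+T)$. Its coefficients are integers that do not depend on $\sigma$.

The quantity $\partial_Id_k(C)$ is the coefficient of $Y^I$ in this sum. The contribution of $P_r$ is an integer polynomial of degree $r$ in the entries of $\Gamma_\sigma^{-1}$, and it is homogeneous of degree $r-|I|$ in those of $Z$. Its value is therefore divisible by $2^{r-|I|}$, so only $r<|I|+j<3j$ matters. Each surviving term of \eqref{eq:expand} has degree at most $|I|+r+(r-|I|)<6j$ in bits.
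\end{proof}

\subsection*{Theorem~\ref{thm:queries}}

We first analyze the two stages separately.

\begin{lemma}\label{lem:row}
Let $A$ be a cyclic $(n-1)\times n$ matrix, for any $n$. Then $\rho\mapsto M_{A_\rho}\bmod2$ is a bijection from $\F_2^n$ to the polynomials over $\F_2$ with constant term $1$ and degree at most $n$.
\end{lemma}

\begin{proof}
Let $S=A^\top A$. By \eqref{eq:cb} and the matrix determinant lemma, in $\F_2[[z]]$ we have
\[
M_{A_\rho}(z)=\det(I+zS+z\rho\rho^\top)=\det(I+zS)\Big(1+\sum_{i\ge0}z^{i+1}\rho^\top S^i\rho\Big).
\]
Extend $\rho$ by zero on the row vertices. Then
\[
\rho^\top S^i\rho=(\adj^i\rho)\cdot(\adj^i\rho)=\one\cdot\adj^i\rho=\rho\cdot\adj^i\one_{\rm row}+\rho\cdot\adj^i\one_{\rm col}.
\]
The first term vanishes for even $i$ and the second for odd $i$. Thus $M_{A_\rho}$ determines the inner products of $\rho$ with all $\adj^i\one_{\rm row}$ and $\adj^i\one_{\rm col}$. These vectors span the space, so the map is injective. Both sets have $2^n$ elements.
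\end{proof}

\begin{lemma}\label{lem:mix}
There is an absolute constant $R$ such that the product of $R$ independent copies of $g_{\gamma,\sigma}$, with $\gamma$ and $\sigma$ uniform, is within total variation distance $o(1)$ of uniform on $O_n$.
\end{lemma}

\begin{proof}
We use two results on the irreducible characters $\chi$ of a finite simple group $G$ of Lie type. Larsen and Tiep \cite{lt} give an absolute constant $\kappa>0$ with
\[
|\chi(g)|\le\chi(1)^{1-\kappa\log|g^G|/\log|G|},
\]
where $g^G$ is the conjugacy class of $g$. Liebeck and Shalev \cite{ls} show that $\sum_{\chi\ne1}\chi(1)^{-2}\to0$ as $|G|\to\infty$.

For fixed $x\ne0$, the vector $\sigma x$ is uniform. So the kernel of $\sigma$ has expected size at most $2$, and $\sigma$ has rank $r\ge q/2$ with probability $1-o(1)$. Condition on such a $\sigma$. Then $g_{\gamma,\sigma}$ is uniform on a conjugacy class, and the image of $g_{\gamma,\sigma}-I$ is a totally isotropic $r$-dimensional subspace of $E$. By Witt's theorem, every such subspace occurs for some $\gamma$. The class therefore has size at least
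\[
\prod_{i=0}^{r-1}\frac{2^{2q-2i}-1}{2^{i+1}-1}\ \ge\ 2^{2qr-3r^2/2-r/2}\ \ge\ 2^{(q^2-q)/2}\ \ge\ |O_n|^{1/5}
\]
for large $n$. Take $R=\lceil10/\kappa\rceil$, and condition on $R$ such classes with representatives $g_i$. By the Diaconis--Shahshahani bound \cite{ds}, the squared total variation distance is at most
\[
\sum_{\chi\ne1}\chi(1)^2\prod_{i=1}^R\frac{|\chi(g_i)|^2}{\chi(1)^2}\le\sum_{\chi\ne1}\chi(1)^{-2}=o(1).\qedhere
\]
\end{proof}

For $B\in\F_2^{n\times n}$, factor the characteristic polynomial of $B^\top B$ as $p_1p_2$, where $p_1$ is the product of the irreducible factors of multiplicity one. Let $t(B)=\deg p_2$.

\begin{lemma}\label{lem:stab}
At most $4^{t(B)^2}$ pairs $(g,g')\in O_n^2$ satisfy $gBg'=B$.
\end{lemma}

\begin{proof}
For such a pair, $g$ commutes with $BB^\top$ and $g'$ commutes with $B^\top B$. Both matrices are symmetric with characteristic polynomial $p_1p_2$. It suffices to show that any such matrix $S$ commutes with at most $2^{t(B)^2}$ elements of $O_n$.

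The space is the orthogonal direct sum of $V_i=\ker p_i(S)$ for $i=1,2$, and an element $g$ commuting with $S$ preserves both. On $V_1$, the characteristic polynomial of $S$ is squarefree, so $g$ acts there as an element of $\F_2[S]\cong\F_2[x]/(p_1)$. It is thus self-adjoint as well as orthogonal, which gives $(g+I)^2=0$ on $V_1$. This ring has no nonzero nilpotents, so $g$ is the identity on $V_1$. Finally, $\dim V_2=t(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:queries}]
By Lemma~\ref{lem:mix}, the 0/1 matrix in any fixed query is within distance $o(1)$ of $Y=gA_\rho g'$, where $g,\rho,g'$ are independent and uniform. By Lemma~\ref{lem:row} and \eqref{eq:cb}, the characteristic polynomial of $Y^\top Y$ is uniform among the $2^n$ monic polynomials of degree $n$.

A polynomial with no simple irreducible factor is a square times a cube. So there are at most $\sum_{2u+3v=t}2^{u+v}\le4\cdot2^{t/2}$ of degree $t$, and
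\[
\Pr[t(Y)>s]\le\sum_{t>s}4\cdot2^{-t/2}\le10\cdot2^{-s/2}.
\]
Now fix $B$ with $t(B)\le s$. At most one $\rho$ puts $A_\rho$ in the orbit of $B$, and given that $\rho$, the matrix $Y$ is uniform on the orbit. By Lemma~\ref{lem:stab} and \eqref{eq:order},
\[
\Pr[Y=B]\le2^{-n}\cdot\frac{4^{s^2}}{|O_n|^2}\le3\cdot4^{s^2}\cdot2^{-n^2}.
\]
These matrices therefore contribute at most $3\cdot4^{s^2}\varepsilon$ to the probability of a wrong answer.
\end{proof}

\subsection*{Theorem~\ref{thm:extract}}

\begin{proof}
We may assume that $b$ is large.

\underline{Padding.} Consider the adjacency matrix of the path on $2\ell$ vertices, over the algebraic closure of $\F_2$. By the three-term recurrence, its characteristic polynomial $\varphi$ satisfies $\varphi(0)=1$ and
\[
(\zeta+\zeta^{-1})\,\varphi(\zeta+\zeta^{-1})=\zeta^{2\ell+1}+\zeta^{-(2\ell+1)}.
\]
Every root thus has the form $\zeta+\zeta^{-1}$ with $\zeta^{2\ell+1}=1$ and $\zeta\ne1$. Hence different prime values of $2\ell+1$ give disjoint sets of roots. At most $2b$ primes give a root in common with the adjacency matrix of $B$.

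Choose $a$ with $b^2\le2^a<2b^2$. By the prime number theorem for the class $3\bmod4$, more than $2b$ odd integers $\ell\in[2^a,\frac54 2^a]$ make $2\ell+1$ prime. Pick one with no common root, which we can test by a gcd computation.

Let $P$ be the $\ell\times(\ell+1)$ matrix of this path together with one isolated column. Let $A=B\oplus P$ and $n=b+\ell+1$. The isolated column has only the eigenvalue $0$, which is not an eigenvalue of the other two summands. So $P$ and $A$ are cyclic by Example~\ref{ex:cyclic}. Also $n$ is admissible, and
\begin{equation}\label{eq:window}
b+1\le k_0\le\ell+1 .
\end{equation}

\underline{An injective linear map.} For $\rho\in\{0,1\}^{\ell+1}$, we have $M_{P_\rho}=M_P+z\sum_i\rho_iM_{P\setminus i}$, where $P\setminus i$ omits column $i$. All these polynomials are easy to compute, since $P$ and $P\setminus i$ are unions of paths. By Lemma~\ref{lem:row}, the $M_{P\setminus i}$ form a basis modulo $2$ of the polynomials of degree at most $\ell$.

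For an integer polynomial $M$ of degree at most $b$, define the affine function $\Phi_M(\rho)=\Lambda(M\,M_{P_\rho})$. We claim that
\begin{equation}\label{eq:inj}
\text{if the linear part of }\Phi_M\text{ vanishes modulo }2,\text{ then }M\equiv0\pmod 2.
\end{equation}
Indeed, $\Lambda(z^iM)$ is then even for $1\le i\le\ell+1$. By \eqref{eq:spike}, the coefficient of $z^{k_0-i}$ in $M$ is even for these $i$. By \eqref{eq:window}, this covers every coefficient.

\underline{Removing the squares.} Write $\Phi=\Phi_{M_B}=\Phi(0)+\sum_iu_i\rho_i$. If $\rho$ is extended by zeros on the columns of $B$, then $\Phi(\rho)=F(A_\rho)$. So Corollary~\ref{cor:correct} computes $\Phi(\rho)^2$ modulo $2^{j+1}$. We will use $O(\ell)$ such values, each computed by $O(\log\ell)$ repetitions and a majority vote.

The values at $0$ and at the $e_i$ give $\Phi$ modulo $2$. Since $M_B(0)=1$, \eqref{eq:inj} shows that some $u_{i^*}$ is odd. For $i\ne i^*$, the identity
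\[
2u_iu_{i^*}=\Phi(e_i+e_{i^*})^2-\Phi(e_i)^2-\Phi(e_{i^*})^2+\Phi(0)^2
\]
gives $u_iu_{i^*}$ modulo $4$. Choose $\rho^0\in\{0,e_{i^*}\}$ with $\Phi(\rho^0)$ odd. For $i\ne i^*$, obtain $\rho^i$ from $\rho^0$ by flipping coordinate $i$, and also coordinate $i^*$ if $u_i$ is odd. Modulo $2$, these points and $\rho^0$ affinely span the hyperplane on which $\Phi$ is odd.

The difference $\delta_i=\Phi(\rho^i)-\Phi(\rho^0)$ is even, and it equals $u_i$ or $u_i\pm u_{i^*}$ with a known sign. Modulo $4$ we have $\delta_i\equiv u_{i^*}\delta_i$ and $u_{i^*}^2\equiv1$, so $\delta_i$ is known modulo $4$. Let $\eta=\pm1$ be the unknown sign with $\eta\Phi(\rho^0)\equiv1\pmod4$. Then $\eta\Phi(\rho^i)\equiv1+\delta_i\pmod4$. An odd integer is determined modulo $2^j$ by its square modulo $2^{j+1}$ and its residue modulo $4$. We therefore know $\eta\Phi$ modulo $2^j$ at all the chosen points.

\underline{Solving for the coefficients.} These values are linear equations over $\Z/2^j$ for the coefficients of $\eta M_B$. We check that the system has full column rank modulo $2$. Suppose that $\Phi_M$ is even at all the chosen points. Then, modulo $2$, either $\Phi_M\equiv0$ or $\Phi_M\equiv1+\Phi$. In the second case, \eqref{eq:inj} applied to $M-M_B$ gives $\Phi_M\equiv\Phi$, a contradiction. In the first case, it gives $M\equiv0$.

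Gaussian elimination with odd pivots now recovers $\eta M_B$ modulo $2^j$. Its constant term reveals $\eta$.
\end{proof}

\subsection*{Theorem~\ref{thm:main}}

For a bipartite graph $K$, let $K[t]$ be obtained by replacing each vertex by $t$ copies and each edge by a complete bipartite graph. We first show how to make a graph cyclic by adding a path.

\begin{lemma}\label{lem:embed}
Let $Y$ be a bipartite graph with $N$ vertices on each side. There is a cyclic $(4N+1)\times(4N+1)$ matrix $B(Y)$, invertible modulo $2$, whose graph is the edge-disjoint union of a Hamiltonian path and a copy of $Y[2]$. The path and the placement of the vertices depend only on $N$.
\end{lemma}

\begin{proof}
Put $L=4N$ and take the path
\[
x_1,x_2,\dots,x_L,\ o,\ y_L,\dots,y_2,y_1,\ w.
\]
The rows are $o$ and the $x_i,y_i$ with $i$ odd. The other vertices are the columns. For each edge $(u,v)\in[N]^2$ of $Y$, join both of $x_{2u-1},y_{2u-1}$ to both of $x_{2N+2v},y_{2N+2v}$. None of these extra edges lies on the path.

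Identify vertices with basis vectors, and put $s_i=x_i+y_i$. The vertices $x_i$ and $y_i$ have the same extra neighbors, and those neighbors add up to a sum of vectors $s_{i'}$.

Let $V$ be an invariant subspace containing $\one_{\rm row}$ and $\one_{\rm col}$. Only $x_1$ and $w$ have odd degree, so $V$ contains $\adj\one_{\rm col}=x_1$, $\adj\one_{\rm row}=w$ and $\adj w=y_1$. We have $\adj s_1=s_2+w$ and $\adj s_i=s_{i-1}+s_{i+1}$ for $1<i<L$, so $V$ contains every $s_i$. Modulo the span of the $s_i$, the extra edges contribute nothing to $\adj$. Hence $V$ contains $x_2,\dots,x_L,o$ in turn, and it is the whole space.

Now let $\adj\xi=0$ and put $d_i=\xi\cdot s_i$. The equation at $o$ gives $d_L=0$. Adding the equations at $x_i$ and $y_i$ gives $d_{L-1}=0$ for $i=L$, and $d_{i-1}=d_{i+1}$ for $1<i<L$. So all $d_i$ vanish, and the extra edges contribute nothing to $\adj\xi$. The adjacency matrix of a path with an even number of vertices is invertible, so $\xi=0$.
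\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be a graph on $\nu$ vertices. Choose independent uniform subsets $V_1,\dots,V_h$ of its vertices. Let $Z$ count the tuples in $V_1\times\dots\times V_h$ whose entries are pairwise adjacent. If $H$ has no $h$-clique, then $Z=0$. Otherwise $Z\bmod2$ is a nonzero multilinear polynomial of degree $h$ in the membership indicators, so $Z$ is odd with probability at least $2^{-h}$. It suffices to compute $Z\bmod2$ and repeat $O(2^h)$ times.

Form a bipartite graph $K$ whose left side is the disjoint union of $V_1,\dots,V_h$ and whose right side consists of copies $V_1',\dots,V_h'$. Join $v\in V_i$ to its copy in $V_i'$. For $i\ne i'$, join $v\in V_i$ to $v'\in V_{i'}'$ if they are adjacent in $H$. Give the edges between $V_i$ and $V'_{i'}$ the color $(i,i')$. There are $k=h^2$ colors. Put
\[
t=2^{2h^2},\qquad j=2h^2(2h+1),
\]
so that $2^j=t^{2h+1}$.

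Let $Z'$ count the matchings of $K[t]$ with exactly one edge of each color. Such a matching projects to a choice of one edge of $K$ of each color. A choice that meets each vertex $v$ in $d(v)$ edges has $\prod_v t(t-1)\cdots(t-d(v)+1)$ preimages. Every choice meets all $2h$ vertex classes. If it meets more than $2h$ vertices, its contribution is divisible by $t^{2h+1}$. The choices that meet exactly $2h$ vertices correspond to the tuples counted by $Z$, and they have $d(v)=h$ at each of those vertices. Thus
\[
Z'\equiv t^{2h}\,((h-1)!)^{2h}\,Z\pmod{t^{2h+1}}.
\]
The $2$-adic valuation of $((h-1)!)^{2h}$ is less than $2h^2$. Hence $Z'\bmod2^j$ determines $Z\bmod2$.

For a set $T$ of colors, let $Y_T$ be the spanning subgraph of $K[t/2]$ formed by the edges with colors in $T$. Inclusion--exclusion gives
\[
Z'=\sum_T(-1)^{k-|T|}\,m_k\big(B(Y_T)\big),
\]
because a matching with $k$ edges that uses all $k$ colors contains no edge of the added path.

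By Lemma~\ref{lem:embed}, Theorem~\ref{thm:extract} applies to each $B(Y_T)$, with $b=O_h(\nu)$. It requires error at most $\varepsilon_{j+1}=2^{-O(h^6)}$. We invoke it $O_h(1)$ times, including the repetitions that make the total failure probability small. Each invocation takes time $O_{h,c}(\nu^{2c+2}\log\nu+\nu^{O(1)})$, where the last exponent is absolute.
\end{proof}

\end{document}
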